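# Spontaneous Symmetry Breaking in Hyperviscous Two Dimensional Flows with Lattice Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A randomly stirred fluid need not inherit the symmetries of its stirring. Hairer and Mattingly conjectured that the two dimensional stochastic Navier–Stokes equations have several invariant measures at small viscosity when the forced modes are degenerate. The known cases concern noises for which the symmetric dynamics is an Ornstein–Uhlenbeck process. When the forced modes span a sublattice of rank two, this dynamics is nonlinear, and the question has been open. This paper settles it for the equations with an arbitrarily small hyperviscous term of order $s>2$ and power law noise on a square sublattice. We show that at every small viscosity the periodic statistics are unstable, and that a nonperiodic invariant measure exists. The transverse Lyapunov exponent is determined up to a subpolynomial factor. The proof shows that typical flows can hardly damp a perturbation, while rare condensates amplify it. The equations without hyperviscosity are not covered.

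## 1 Introduction

Two dimensional turbulence builds structures larger than the ones that stir it [13]. Vortices merge, and jets appear at the size of the container. If the stirring is spatially periodic, such structures can form only by breaking the periodicity. The long time statistics then depend on the initial state as well as on the force.

A standard model for this question is the vorticity equation on $\mathbb T=\mathbb R^2/(2\pi n\mathbb Z)^2$, with $n\ge2$:

$$d\omega+B(\omega,\omega)\,dt=-\nu A\omega\,dt+\sqrt\nu\,dW,\qquad W=\sum_{k\in\mathbb Z^2\setminus0}b_k\beta_k e_k. \tag{1.1}$$

Here $B(f,g)=Kf\cdot\nabla g$ and $K=\nabla^\perp\Delta^{-1}$. The $\beta_k$ are independent Brownian motions, and the $e_k$ are the real orthonormal Fourier modes of period $2\pi$. The dissipation is

$$A=(1-\kappa)(-\Delta)+\kappa(-\Delta)^s,\qquad s>2,\quad 0<\kappa\le1 .$$

The box contains $n^2$ periods of the noise, so the space $\mathcal P$ of $2\pi$-periodic fields is invariant. After rescaling, (1.1) is an equation on the standard torus with a fixed noise on the sublattice $n\mathbb Z^2$ and viscosity proportional to $\nu^{2/3}$.

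For $\kappa=0$, Hairer and Mattingly [8] proved unique ergodicity when the forced modes generate the full lattice and do not all have the same length. They conjectured that other forcings give several invariant measures at small viscosity [8, Remark 2.4]. Analogous transitions were proved for the Lorenz system [4], the Lorenz 96 model [2], and Galerkin truncations forced on one Fourier shell [11]. Liu, Liu and Shi [21] recently treated the full equations forced on one shell.

In all these works the symmetric dynamics is Gaussian and moves slowly through steady states. For a lattice of rank two it is a nonlinear flow, whose invariant measure is not known. This case is singled out in [11, Remark 3.3] and [21, Section 1.2] as a further difficulty. This paper resolves it for (1.1).

### 1.1 Main results in a simplified setting

Perturbations of a periodic solution follow

$$\partial_t\eta+L_\omega\eta=-\nu A\eta,\qquad L_fg=B(f,g)+B(g,f). \tag{1.2}$$

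The transverse Lyapunov exponent $\lambda$ is the top growth rate of (1.2) on the orthogonal complement of $\mathcal P$.

**Theorem 1.1.** *Let $n\ge2$, $s>2$, $0<\kappa\le1$, and $b_k=|k|^{-\alpha}$ with $\alpha>2s+12$. Then (1.1) has exactly one invariant measure $\mu$ on $\mathcal P$. For all sufficiently small $\nu$:*

*i) the transverse exponent of $\mu$ satisfies $\exp(-C(\log\frac1\nu)^{4/5})\le\lambda\le C$;*

*ii) there is a second ergodic invariant measure $\mu'$, and $\mu'(\mathcal P)=0$.*

The general statement is Theorem 5.1. The noise is fixed as $\nu\to0$, and one doubling of the period is enough. For fixed noise and viscosity $\nu'$, part i) gives the exponent $(\nu')^{-1/2+o(1)}$. This is the power found for one shell in [21].

Two restrictions should be stated plainly. The coefficient $\kappa$ is arbitrary but positive, and all modes of the sublattice are forced. The lattice case of the conjecture in its original form, with $\kappa=0$ and finitely many forced modes, remains open.

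### 1.2 Growth and loss of perturbations

Put $\ell=\log(1/\nu)$, and consider a time interval of length $T\approx\nu^{-\gamma}$, with $\gamma$ small. The proof compares three effects.

- The noise prevents a perturbation from avoiding the most amplified direction. Norms of consecutive propagators multiply, at a cost of order $\ell$ in the logarithm.
- Except with probability $O(1/T)$, every propagator inside the interval has norm at least $1/2$.
- With probability $\exp(-O(\ell^{4/5}))$, the flow condenses into the gravest periodic modes. It then amplifies perturbations by $\exp(\ell^{7/5})$ within a time of order $\ell^{11/10}$.

Condensates are rare, but they occur many times within the time $T$. Each gains more than it costs. No description of a typical flow is needed.

### 1.3 Connection to earlier methods

The passage from a positive exponent to a second measure belongs to stochastic persistence [2, 4, 6]. We use a contradiction for time averages, as in [21]. The papers [11, 21] show that noise creates a polynomially small unstable component, and [21] does so by conditioning on an Ornstein–Uhlenbeck bridge. Section 2 develops this idea for a nonlinear background and arbitrary frequencies, with an iteration in the spirit of Norris's lemma [22]. Transfer from high to low frequencies by noise was studied in [9, 10]. Positive exponents for the full equations with specially constructed steady forces were obtained in [17].

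Our Euler instability uses the method of Lin [19], the parity splitting of [18], and the convexity argument of [16]. Related instability theorems appear in [3, 20]. The main new elements are the bound on decay in Section 3 and its comparison with rare events.

### 1.4 Paper arrangement and preliminaries

Sections 2, 3 and 4 establish the three effects above, and Section 5 combines them. The longer verifications are in the appendix. We assume the following throughout.

**Assumption 1.2.** *For some integer $m\ge2s+10$,*

$$\sum|k|^{2m}b_k^2<\infty,\qquad b_k\ge c|k|^{-m-3},\qquad b_*:=\sum(2|k|^{-2}-1)b_k^2>0 .$$

The last condition says that the enstrophy input is less than twice the energy input. The noise of Theorem 1.1 satisfies the assumption with $m=\lceil\alpha\rceil-2$.

We write $\|\cdot\|$ for the $L^2$ norm with normalized measure, and $\|f\|_r=\|(-\Delta)^{r/2}f\|$. The state space is the mean zero space $H^m$, and $P$ is the projection onto $\mathcal P$. Let

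$$\Xi_1=\{(\theta,0):\theta\in n^{-1}\mathbb Z,\ -\tfrac12<\theta\le\tfrac12,\ \theta\ne0\},$$

and let $\Xi_2$ be its image under exchange of coordinates. For $\xi\in\Xi_1\cup\Xi_2$, the sector $H_\xi$ consists of the complex $L^2$ functions with Fourier support in $\xi+\mathbb Z^2$. For periodic $\omega$, the propagator $\Phi_{t,t'}$ of (1.2) preserves each sector. Its restriction is $\Phi^\xi_{t,t'}$, and we drop $\xi$ when it is fixed. The propagator $U_{t,t'}$ of $\partial_t+K\omega\cdot\nabla+\nu A$ is an $L^2$ contraction.

The viscosity is always small. Constants $C,c$ may change from line to line and do not depend on $\nu$ or on initial data. We write $dM$ for martingale increments, and set

$$\hat q=\nu^{-1}+\|\omega_0\|_m,\qquad N(f)=\|A^{1/2}f\|/\|f\| .$$

**Lemma 1.3.** *Equation (1.1) is well posed in $H^m$, with pathwise continuous dependence on $\omega_0$. For $j\ge1$ and $t\ge0$, with $C$ independent of $j$,*

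$$\mathbb E\sup_{[t,t+1]}\|\omega\|_m^{2j}\le C_j\hat q^{Cj},\qquad \limsup_{t\to\infty}\mathbb E\|\omega_t\|_m^{2j}\le C_j\nu^{-Cj}. \tag{1.3}$$

*The time averaged laws are tight in $H^m$. There is exactly one invariant measure $\mu$ on $\mathcal P$, and $\int(\|\omega\|_s^2+\|\omega\|^{2j})\,d\mu\le C_j$.*

**Lemma 1.4.** *Let $f$ solve (1.2) in a sector, or its time reversed adjoint, with $0\ne f_0\in H^{m-1}$. Then $f_t\ne0$, and*

$$\Big|\frac d{dt}\log\|f\|+\nu N(f)^2\Big|\le C\|\omega\|_s,\qquad \frac d{dt}N(f)\le C\nu^{-1}\|\omega\|_s^2. \tag{1.4}$$

*If $q\ge\nu^{-1}+\sup_{[0,t]}\|\omega\|_m$ and $1/q\le t\le q$, then*

$$N(f_t)^2\le q^C\big(1+\log^+(\|f_0\|/\|f_t\|)\big), \tag{1.5}$$

$$\|f_t\|_{m-1}\le(q+N(f_0))^C\|f_t\|. \tag{1.6}$$

*The statements up to (1.5) also hold for $f=\omega-P\omega$, when $\omega$ solves (1.1) with $\omega_0\notin\mathcal P$.*

## 2 Polynomial gluing cost from nondegenerate noise

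Fix $\omega_0\in\mathcal P$ and $0\ne v\in H_\xi\cap H^{m-1}$, and put $\eta_t=\Phi_{0,t}v$. We call $q$ *admissible* if $q\ge\hat q+N(v)$.

**Proposition 2.1.** *If $q$ is admissible and $2/q\le t+1/q\le t'\le q$, then*

$$\mathbb P\Big(\|\Phi_{t,t'}\|\ge\tfrac12,\ \ \|\eta_{t'}\|<q^{-C}\|\Phi_{t,t'}\|\,\|\eta_t\|\Big)\le1/q .$$

The proof combines two lemmas. Write $L_k=L_{e_k}$. The first lemma allows a test vector that depends on the future.

**Lemma 2.2.** *Let $q$ be admissible, $1/q\le t\le q$ and $|k|\le q$. Let $w\in H_\xi$ be a measurable function of $(\omega_r)_{r\ge t}$. Then*

$$\mathbb P\Big(\|w\|\le q,\ \ |\langle L_k\eta_t,w\rangle|\ge q^{-1}\|\eta_t\|,\ \ |\langle\eta_t,w\rangle|\le q^{-C}\|\eta_t\|\Big)\le1/q .$$

The second says that four interactions connect any two vectors of a sector.

**Lemma 2.3.** *Let $v,w\in H_\xi$ be unit vectors with $\|v\|_{12}+\|w\|_{12}+2\le q$. There are $k_1,\dots,k_4$ with $|k_i|\le q^C$ such that $|\langle L_{k_1}\cdots L_{k_4}v,w\rangle|\ge q^{-C}$.*

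*Proof of Proposition 2.1.* Fix a dense sequence of smooth unit vectors in $H_\xi$. Let $\phi$ be the first one with $\|\Phi_{t,t'}^*\phi\|\ge\frac12\|\Phi_{t,t'}\|$, and put $w=\Phi_{t,t'}^*\phi/\|\Phi_{t,t'}^*\phi\|$.

By (1.3), $\sup_{[0,q]}\|\omega\|_m\le q^C$ except with probability $q^{-3}$. Assume this bound and $\|\Phi_{t,t'}\|\ge\frac12$. By (1.4), $\|\Phi_{r,t'}^*\phi\|\ge\exp(-q^C)$ at the midpoint $r$ of $[t,t']$. So (1.5) bounds the frequency there by $q^C$, and (1.6) gives $\|w\|_{12}\le q^C$. It also gives $\|\eta_t\|_{12}\le q^C\|\eta_t\|$.

For a word $(k_1,\dots,k_4)$ and $0\le i\le4$, set

$$w_i=L_{k_i}^*\cdots L_{k_1}^*w,\qquad x_i=|\langle\eta_t,w_i\rangle|/\|\eta_t\| .$$

By Lemma 2.3, there are fixed powers $q'\ge q$ and $q_4\ge(q')^{10}$ of $q$ with the following property. Some word with letters of size at most $q'$ has $x_4\ge1/q_4$ and $\|w_i\|\le q_4$ for all $i$.

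Put $q_{i-1}=q_i^C$, with $C$ from Lemma 2.2. For a fixed word, that lemma bounds the probability of

$$\{\|w_{i-1}\|\le q_i,\ x_i\ge1/q_i,\ x_{i-1}\le1/q_{i-1}\}$$

by $1/q_i$. There are at most $C(q')^8$ words, so $x_0\ge1/q_0$ except with probability $1/(2q)$. Finally,

$$\|\eta_{t'}\|\ge|\langle\eta_{t'},\phi\rangle|\ge\tfrac12\|\Phi_{t,t'}\|\,\|\eta_t\|\,x_0 .\qquad\square$$

## 3 Slow decay from transported vorticity

Let $T_1=\lceil\ell^{11/10}\rceil$, and let $T\in[\nu^{-\gamma},2\nu^{-\gamma}]$ be a multiple of $T_1$. Put $\epsilon=\nu^{1/(2s)}$, and let $X_t$ be the flow of $u=K\omega$. Define the set $\mathcal R$ of *regular* paths in $C([0,T];\mathcal P)$ by

$$\sup_{t\le T}\|\omega_t\|_s<T^2,\qquad\|\omega_0\|>T^{-s},\qquad\sup_{t\le T}\|\omega_t\circ X_t-\omega_0\|<T^3\epsilon .$$

This set is open.

**Proposition 3.1.** *If $\gamma>0$ is small enough, then $\mathbb P_\mu(\mathcal R^c)\le C/T$. On $\mathcal R$, we have $\|\Phi^\xi_{t,t'}\|\ge\frac12$ for every sector and all $0\le t\le t'\le T$.*

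The probability bound is verified in A.3. Below, $\epsilon_1$ denotes any quantity bounded by $T^C\epsilon^c$. These exponents do not depend on $\gamma$. We fix $\gamma$ so small that $\epsilon_1$ is negligible against the finitely many negative powers of $T$ that occur in Sections 3 and 4.

We use the mollifier $G=e^{\epsilon^2\Delta}$, which satisfies

$$\|f-Gf\|+\nu\|AGf\|\le C\epsilon\|f\|_1,\qquad\|[u\cdot\nabla,G]f\|\le C\epsilon\|\nabla u\|_\infty\|f\|_1. \tag{3.1}$$

### 3.1 A ball with polynomial stretching

Particles that stay on a regular level curve of the vorticity can be sheared, but they cannot separate exponentially.

**Lemma 3.2.** *On $\mathcal R$, there is a ball of radius $T^{-C}$ on which $|DX_t|\le T^C$ for all $t\le T$.*

*Proof.* Let $\varsigma=\min(s-2,\frac12)$ and $t_j=jT^{-2}$, $0\le j\le T^3$. The maps $Y_j=X_{t_{j+1}}\circ X_{t_j}^{-1}$ have first and second derivatives bounded by $C$. The function $\omega_{t_{j+1}}\circ Y_j-\omega_{t_j}$ is at most $2T^3\epsilon$ in $L^2$ and at most $CT^2$ in $C^{1,\varsigma}$. By interpolation,

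$$\|\omega_{t_{j+1}}\circ Y_j-\omega_{t_j}\|_{C^1}\le\epsilon_1. \tag{3.2}$$

We next find a level that is regular at all times $t_j$, following Yomdin [23]. Cut the periodic cell into squares $\square$ of side $h$, and put $\delta=h^3$. For $f=\omega_{t_j}$, the fractional Bramble–Hilbert lemma [5] gives quadratic polynomials $p_\square$ with

$$\|f-p_\square\|_{L^\infty(\square)}+h\|\nabla(f-p_\square)\|_{L^\infty(\square)}\le h^{1+\varsigma}a_\square,\qquad\sum a_\square^2\le C\|f\|_{2+\varsigma}^2 .$$

The set $\square\cap\{|\nabla f|\le\delta\}$ lies in the convex set $\square\cap\{|\nabla p_\square|\le\delta+h^\varsigma a_\square\}$. Its image under $f$ therefore lies in an interval of length $C(\delta+h^{1+\varsigma}a_\square)$.

The $\delta$-neighborhoods of these intervals, for all squares and all $j$, have total length at most $CT^5h^\varsigma$. This is less than $T^{-s}$ for a suitable $h\approx T^{-C}$. The range of $\omega_0$ is longer than $T^{-s}$. So it contains a level $c_*$ such that, for every $j$,

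$$|\omega_{t_j}(x)-c_*|\le\delta\quad\Longrightarrow\quad|\nabla\omega_{t_j}(x)|>\delta .$$

Take a ball of radius $c\delta T^{-2}$ on which $|\omega_0-c_*|\le\delta/2$. For $x$ in this ball, put $x_j=X_{t_j}(x)$ and $g_j=\nabla\omega_{t_j}(x_j)$. By (3.2), the level of $x_j$ stays within $\delta$ of $c_*$. Hence $\delta\le|g_j|\le CT^2$.

Also by (3.2), $DY_j(x_j)^{\mathsf T}g_{j+1}=g_j+O(\epsilon_1)$. Since $\det DY_j=1$, its matrix in the bases $(g_j^\perp,g_j/|g_j|^2)$ is

$$\begin{pmatrix}1&O(T^C)\\0&1\end{pmatrix}+O(\epsilon_1).$$

Products of at most $T^3$ such triangular matrices are bounded by $T^C$, and the errors change the products by $O(\epsilon_1)$. $\square$

### 3.2 Removing the nonlocal term

Use bump functions with disjoint supports in this ball, and extend them by $f(x+2\pi k)=e^{2\pi i\xi\cdot k}f(x)$. This gives a subspace $\mathcal V\subset H_\xi$ of dimension $T^{12}$ on which $\|f\|_1\le T^C\|f\|$.

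For a unit vector $f\in\mathcal V$, put $f_t=f\circ X_t^{-1}$. By Lemma 3.2 and incompressibility, $\|f_t\|=1$ and $\|f_t\|_1\le T^C$. With $\zeta_r=U_{t,r}f_t$, (3.1) gives

$$\frac d{dr}\langle\zeta_r,Gf_r\rangle=\langle\zeta_r,[u\cdot\nabla,G]f_r-\nu AGf_r\rangle=O(\epsilon_1).$$

Therefore $\|U_{t,t'}f_t\|\ge1-\epsilon_1$ for every such $f$.

Cut $[t,t']$ at points $r_j$ into at most $T^3$ steps of length at most $T^{-2}$. On each step $U$ is bounded in $H^{-1}$, by duality with the $H^1$ energy estimate. Since $\|B(g,\omega)\|\le CT^2\|g\|_{-1}$, Duhamel's formula gives

$$\|(\Phi_{r_j,r_{j+1}}-U_{r_j,r_{j+1}})g\|\le C\|g\|_{-1}.$$

Now require that no $\Phi_{t,r_j}f_t$ has Fourier modes of size at most $T^4$. These are at most $CT^{11}$ linear conditions, so some unit vector $f\in\mathcal V$ satisfies them. For this vector,

$$\|\Phi_{t,t'}f_t-U_{t,t'}f_t\|\le(1+CT^{-4})^{T^3}-1\le C/T .$$

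Thus $\|\Phi_{t,t'}\|\ge\frac12$, as claimed in Proposition 3.1.

## 4 Fast growth from rare condensates

Put $\Gamma=\ell^{7/5}$.

**Proposition 4.1.** *There is $i\in\{1,2\}$, possibly depending on $\nu$, such that*

$$\mathbb P_\mu\Big(\min_{\xi\in\Xi_i}\|\Phi^\xi_{0,T_1}\|>e^\Gamma\Big)\ge\exp(-C\ell^{4/5}).$$

Write $\omega=z+y$, where $z$ is the projection onto the modes $|k|=1$. Then

$$z=a_1\cos(x_1-h_1)+a_2\cos(x_2-h_2),\qquad a_1,a_2\ge0,$$

and $B(z,z)=0$. We have no control of the ratio $a_1/a_2$, so instability is needed for every ratio.

### 4.1 Instability of all gravest modes

**Lemma 4.2.** *Let $\psi=a_1\cos x_1+a_2\cos x_2$ with $0\le a_1\le a_2$ and $a_2>0$. For $\xi=(\theta,0)\in\Xi_1$, the operator $e^{-L_\psi}$ on $H_\xi$ has spectral radius greater than one.*

*Proof.* We have $-L_\psi=\mathcal D\mathcal M$, where $\mathcal D=\nabla^\perp\psi\cdot\nabla$ and $\mathcal M=1+\Delta^{-1}$. The skew operator $\mathcal D$ exchanges even and odd functions of $x_2$. On odd functions in $H_\xi$, $\mathcal M$ is positive and boundedly invertible.

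Let $\phi=e^{i\theta x_1}$, and let $\Pi_0$ be the orthogonal projection onto $\ker\mathcal D$ in $H_\xi$. Streamlines with $|\psi|<a_2-a_1$ connect $x$ to $x+(2\pi,0)$. Every $f\in\ker\mathcal D$ therefore vanishes on them.

Up to a null set, the other streamlines fill two eyes per cell, centered at $(0,0)$ and $(\pi,\pi)$. Each eye lies in a translate of $\{|x_1|+|x_2|<\pi\}$, because

$$\psi-(a_2-a_1)=2a_1\cos^2(x_1/2)-2a_2\sin^2(x_2/2).$$

In an eye, $f$ is even in $x_1$ about the center. So $\|\Pi_0\phi\|^2$ is at most the average of $\cos^2\theta x_1$ over this diamond:

$$\|\Pi_0\phi\|^2\le\frac12+\frac12\Big(\frac{\sin\pi\theta}{\pi\theta}\Big)^2<1-\theta^2 .$$

For the last step, the product formula for the sine gives

$$\frac{\sin\pi\theta}{\pi\theta}\le(1-\theta^2)(1-\theta^2/4)\le1-\tfrac{19}{16}\theta^2,$$

whose square is less than $1-2\theta^2$ when $0<\theta^2\le\frac14$.

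The even function $\phi'=\phi-\Pi_0\phi$ thus has $\|\phi'\|^2>\theta^2$, and

$$\langle\mathcal M\phi',\phi'\rangle\le\|\phi'\|^2-\theta^{-2}\|\phi'\|^4<0 .$$

It lies in the closure of the range of $\mathcal D$. So there is a smooth odd $g_0$ with $\langle\mathcal M\mathcal Dg_0,\mathcal Dg_0\rangle<0$.

Solve $\dot\eta=\mathcal D\mathcal M\eta$ from $\eta_0=\mathcal Dg_0+\sigma\mathcal M^{-1}g_0$. Choose $\sigma>0$ so that the conserved quantity $\langle\mathcal M\eta,\eta\rangle$ vanishes. Let $\eta^o$ be the odd part, and put $g_t=g_0+\int_0^t\mathcal M\eta^o$. The even part is then $\mathcal Dg_t$. For $I=\langle\mathcal M^{-1}g,g\rangle$ we find

$$\ddot I=2\langle\mathcal M\eta^o,\eta^o\rangle-2\langle\mathcal M\mathcal Dg,\mathcal Dg\rangle=4\langle\mathcal M\eta^o,\eta^o\rangle\ge\dot I^2/I .$$

Hence $\dot I/I\ge2\sigma$, and $\langle\mathcal M\eta^o,\eta^o\rangle\ge\sigma^2I_0e^{2\sigma t}$. $\square$

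This growth survives small perturbations and a slow drift of the phases.

**Lemma 4.3.** *There is $\delta>0$ with the following property. Let $\nu\le\delta$, $S\ge1/\delta$, and $\omega\in C([0,S];\mathcal P)$. Suppose the amplitudes of $z_t$ stay within $\delta$ of a fixed point $a$ with $0\le a_1\le a_2$ and $|a|^2=2$. Suppose also that*

$$\|z_t-z_{t'}\|+\int_t^{t'}\|y_r\|_{s/2}\,dr\le\delta\qquad\text{for }0\le t'-t\le1 .$$

*Then $\|\Phi^\xi_{0,S}\|\ge\delta e^{\delta S}$ for all $\xi\in\Xi_1$.*

### 4.2 Probability of a condensate

Put $R=\ell^{2/5}$ and $D=\ell^{1/40}$. Define the event

$$\mathcal C=\Big\{\|\omega_0\|\ge R/4,\quad\|y_0\|^2\le D,\quad\int_0^{T_1}\|y_t\|_s^2\,dt\le DT_1\Big\}.$$

**Lemma 4.4.** $\mathbb P_\mu(\mathcal C)\ge e^{-CR^2}$.

*Proof of Proposition 4.1.* By Lemma 4.4 and Proposition 3.1, $\mathcal C\cap\mathcal R$ has probability at least $\exp(-C\ell^{4/5})$. Work on this event, and put $R'=\|\omega_0\|$.

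The function $\tilde\omega_t=\omega_0\circ X_t^{-1}$ is within $\epsilon_1$ of $\omega_t$ in $L^2$, and solves $\partial_t\tilde\omega=-B(\omega,\tilde\omega)$. Its $L^2$ norm is constant, and

$$\frac d{dt}\|\tilde\omega\|_{-1}^2=-2\langle B(\omega-\tilde\omega,\tilde\omega),\tilde\omega\rangle_{-1}=O(\epsilon_1).$$

The quantity $Q=\|\omega\|^2-\|\omega\|_{-1}^2$ lies between $\frac12\|y\|^2$ and $\|y\|^2$. So $\|y_t\|^2\le3D$ for $t\le T_1$. Projecting the equation for $\tilde\omega$, and using $B(z,z)=0$, gives

$$\|z_t-z_{t'}\|\le C\sqrt D\qquad\text{for }|t-t'|\le1/R'.$$

Consider the path $\omega_{t/R'}/R'$ on $[0,R'T_1]$, with viscosity $\nu/R'$. Its full propagator is $\Phi_{0,T_1}$. Its $z$ component changes by $o(1)$ in unit time. Since $\|y\|_{s/2}^2\le\|y\|\|y\|_s$, the integral in Lemma 4.3 is at most

$$C(D^2T_1/R'^3)^{1/4}\le C\ell^{-1/80}.$$

At each time, the rescaled $z$ component is within $o(1)$ in $L^2$ of a rearrangement of its initial value. The distribution of $z$ determines $a_1^2+a_2^2$ and $a_1+a_2$, and hence the unordered pair of amplitudes. By compactness this pair stays within $o(1)$ of its initial value. By continuity in time, so does the ordered pair.

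Lemma 4.3 now applies, after a possible exchange of coordinates. It gives norms at least $\delta e^{\delta RT_1/4}>e^\Gamma$. One of the two choices of coordinates carries half of the probability. $\square$

## 5 Symmetry breaking for general lattice noise

Let $i$ be as in Proposition 4.1. Let $\mathcal S$ be the invariant space of fields that are $2\pi$-periodic in $x_{3-i}$. For $\omega\in\mathcal S$, the field $\omega-P\omega$ lies in the sum of the sectors with $\xi\in\Xi_i$. By Kingman's theorem, $\lambda_\xi=\lim t^{-1}\log\|\Phi^\xi_{0,t}\|$ exists $\mathbb P_\mu$-almost surely and equals the limit of the expectations.

**Theorem 5.1.** *Under Assumption 1.2, the following hold for all sufficiently small $\nu$.*

*1) $\exp(-C\ell^{4/5})\le\lambda_\xi\le C$ for all $\xi\in\Xi_i$.*

*2) If $\omega_0\in\mathcal S\setminus\mathcal P$, no subsequence of the laws $S^{-1}\int_0^S\operatorname{Law}(\omega_t)\,dt$ converges to $\mu$ as $S\to\infty$.*

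*3) There is an ergodic invariant measure $\mu'$ with $\mu'(\mathcal P)=0$.*

### 5.1 Growth over one long interval

For a periodic path, let $Z$ count the indices $1\le j<T/T_1$ for which $\min_{\xi\in\Xi_i}\|\Phi^\xi_{jT_1,(j+1)T_1}\|>e^\Gamma$. Put

$$I=\int_0^T(1+\|\omega_t\|_s)\,dt,\qquad Y=1+Z1_{\mathcal R}+I1_{\mathcal R^c}.$$

**Lemma 5.2.** *Let $\omega_0\in\mathcal P$, let $0\ne v\in H^{m-1}$ lie in the sum of the sectors with $\xi\in\Xi_i$, and let $q\ge\hat q+N(v)$. For every $j$, with probability at least $1-q^{-j}$,*

$$\log\frac{\|\Phi_{0,T}v\|}{\|v\|}\ge\Gamma Z1_{\mathcal R}-C_jY\log q. \tag{5.1}$$

*Proof.* Passing to the largest component of $v$, and from $q$ to $nq$, we may assume that $v$ lies in one sector. Except with probability $q^{-j}/2$, the norm $\|\omega\|_m$ stays below a power of $q$ on $[0,T]$.

Fix a small $c_0>0$. Take a grid that contains the integers and whose mesh is a large negative power of $q$. Then each step contributes at most $c_0/2$ to $I$. By (1.4), the first step preserves half of the norm of $v$. Apply Proposition 2.1, with a sufficiently high power of $q$, to all pairs of positive grid points.

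On $\mathcal R$, cut the remaining time into the $Z$ counted windows and at most $Z+1$ gaps. Proposition 3.1 applies to the gaps, and (5.1) follows.

On $\mathcal R^c$, cut it into at most $CI$ intervals that each contribute at most $c_0$ to $I$. Their propagators have norm at least $\frac12$. To see this, start (1.2) from $\phi=e^{i\xi\cdot x}$ and use $|\frac d{dt}\langle\eta,\phi\rangle|\le C(1+\|\omega\|_s)\|\eta\|$ together with (1.4). Again (5.1) follows. $\square$

**Lemma 5.3.** *Fix $M\ge2$. For small $\nu$ there is a lower semicontinuous function $\mathcal J$ on $\mathcal P$ such that $|\mathcal J|\le\hat q^C$ and $\int\mathcal J\,d\mu\ge T\exp(-C\ell^{4/5})$, with the following properties. For $\omega_0$ and $v$ as in Lemma 5.2,*

$$\mathbb E\log\frac{\|\Phi_{0,T}v\|}{\|v\|}\ge\mathcal J(\omega_0)-\nu^M\big(N(v)^2+\hat q^C\big). \tag{5.2}$$

*For a solution of (1.1) with $\omega_0\in\mathcal S\setminus\mathcal P$, put $\eta=\omega-P\omega$ and $q=\hat q+N(\eta_0)$. Then*

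$$\mathbb E\log\frac{\|\eta_T\|}{\|\eta_0\|}\ge\mathcal J(P\omega_0)-\nu^M\big(N(\eta_0)^2+\hat q^C\big)-q^C1\{\|\eta_0\|>\exp(-q\hat q^C)\}. \tag{5.3}$$

*The constants $C$ do not depend on $M$.*

### 5.2 Long time averages

*Proof of Theorem 5.1.* We first prove 2). Suppose that the averaged laws converge to $\mu$ along a sequence $S\to\infty$. Put

$$x(t)=\mathbb E\log\|\eta_t\|,\qquad\Lambda_S=\frac1{ST}\int_S^{S+T}x(t)\,dt .$$

By (1.3) and (1.4), $x$ is locally bounded, and it is bounded above. In particular $\limsup\Lambda_S\le0$. Integrating (1.4) also gives

$$\frac\nu S\int_0^S\mathbb E N(\eta_t)^2\,dt\le-\Lambda_S+\nu^{-C}+o(1). \tag{5.4}$$

Apply (5.3) at time $t$ by the Markov property, and average over $t\in[0,S]$. The left side averages to $T\Lambda_S+o(1)$. By lower semicontinuity and (1.3), the average of $\mathbb E\mathcal J(P\omega_t)$ is at least $\int\mathcal J\,d\mu-o(1)$.

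The last term of (5.3) vanishes in the limit. To see this, put $\mathcal K_t=\nu^{-1}+\sup_{[t-1,t]}\|\omega\|_m$ for $t\ge1$. When the indicator equals one, (1.5) gives

$$N(\eta_t)^2\le\mathcal K_t^C\,(1+N(\eta_t)),$$

and hence $N(\eta_t)\le\mathcal K_t^C$. This use of a logarithmic bound on the frequency is akin to [14]. The term is therefore at most

$$\mathcal K_t^C\,1\{\|\eta_t\|>\exp(-\mathcal K_t^C)\}.$$

All moments of $\mathcal K_t$ are bounded in $t$, and $\eta_t$ tends to zero under the averaged laws. So the averaged expectation tends to zero.

Insert (5.4), and fix $M$ larger than the exponents that have appeared. We obtain

$$(T-\nu^{M-1})\Lambda_S\ge\int\mathcal J\,d\mu-1-o(1). \tag{5.5}$$

The right side has a positive limit for small $\nu$. This contradicts $\limsup\Lambda_S\le0$.

For 1), take $\omega$ stationary with law $\mu$, and $\eta_t=\Phi_{0,t}e^{i\xi\cdot x}$. Then (5.2) and (5.4) give (5.5) in the same way. Since $\lambda_\xi\ge\limsup\Lambda_S$, the lower bound follows. The upper bound follows from (1.4) and Lemma 1.3.

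For 3), take any limit point of the averaged laws in 2). It is invariant and differs from $\mu$, so it is not concentrated on $\mathcal P$. Since $\mathcal P$ is invariant, one of its ergodic components gives $\mathcal P$ measure zero. $\square$

Theorem 1.1 follows, because the upper bound in 1) holds on the whole complement of $\mathcal P$.

## 6 Conclusion

Theorem 5.1 shows that periodic stirring does not force periodic statistics, even when the periodic flow is fully nonlinear. The instability is proved by comparing two rare events. Condensates have subpolynomially small probability, while flows that can damp all perturbations have polynomially small probability.

The nonlinear part of the proof and the gluing estimate use only polynomial bounds. Hyperviscosity is needed most in Lemma 3.2, where a bound in $H^s$ with $s>2$ supplies regular level curves. The ordinary enstrophy balance gives only $H^1$. The lower bound on $b_k$ is needed in Lemma 2.2, to return a controlled path exactly to the original one. Removing these two restrictions is the natural next step.

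## Appendix

### A.1 Some useful tools

*Proof of Lemma 1.3.* We recall the standard estimates, as in [15]. Itô's formula gives $\mathbb E\|\omega_t\|^{2j}\le e^{-c\nu t}\|\omega_0\|^{2j}+C_j$. The product rule gives

$$|\langle B(\omega,\omega),\omega\rangle_m|\le C\|\omega\|_2\|\omega\|_m\|\omega\|_{m+1}.$$

Since $2m+3<2(m+s)$, interpolation and Young's inequality yield

$$d\|\omega\|_m^2\le\big(-c\nu\|\omega\|_{m+s}^2+(\nu^{-1}+\|\omega\|)^C\big)dt+dM,\qquad d\langle M\rangle\le C\nu\|\omega\|_m^2\,dt .$$

Taking powers, and using the Gronwall and Burkholder inequalities, gives (1.3). The dissipative term gives tightness. The difference $d$ of two solutions solves (1.2) around their mean, and $|\langle L_fd,d\rangle_m|\le C\|f\|_m\|d\|_m\|d\|_{m+1}$. This gives uniqueness and continuity. Solutions exist by Galerkin approximation, and invariant measures exist by time averaging. Their bound in $H^s$ is the enstrophy balance.

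For uniqueness on $\mathcal P$ we use asymptotic coupling [7]. Take initial points that are typical for two ergodic measures. Add to the second solution $\omega'$ the drift $-\Lambda(\omega'-\omega)$, projected onto the finitely many modes where $\nu A\le\Lambda$. Then

$$\frac d{dt}\log\|\omega'-\omega\|\le-\Lambda+C\|\omega\|_s .$$

For large $\Lambda$ the difference decays exponentially, so the added drift is almost surely square integrable on $[0,\infty)$. By Girsanov's theorem, the law of $\omega'$ is absolutely continuous with respect to the uncontrolled law. The time averages of the two solutions agree, and hence so do the measures. $\square$

*Proof of Lemma 1.4.* In each case $\dot f+\nu Af=g$, with

$$\|g\|\le C\|\omega\|_s\|f\|_1,\qquad|\operatorname{Re}\langle g,f\rangle|\le C\|\omega\|_s\|f\|^2 .$$

In the nonlinear case $g=-(1-P)(B(\omega,f)+B(f,P\omega))$. This gives the first part of (1.4). The classical computation of [1] gives

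$$\frac12\frac d{dt}N^2=\frac{-\nu\|(A-N^2)f\|^2+\operatorname{Re}\langle g,(A-N^2)f\rangle}{\|f\|^2}\le C\nu^{-1}\|\omega\|_s^2N^{2/s}.$$

As $N\ge c$ and $s>2$, the second part follows. So $N$ stays finite and $f$ cannot vanish. The first part of (1.4) bounds $\min_{[0,t]}N$, and the second part then gives (1.5).

In the linear cases, the terms containing $\omega$ contribute at most $Cq\|f\|_r^2$ to the $H^r$ energy estimate, for integers $r\le m-1$. So for $\tau\le1/q$,

$$\|f_t\|_r\le C\|f_{t-\tau}\|_r,\qquad\|f_t\|_{m-1}\le C(\nu\tau)^{-m}\|f_{t-\tau}\|. \tag{A.1}$$

By (1.4), $\|f_{t-\tau}\|\le2\|f_t\|$ for $\tau=(q+N(f_0))^{-C}$. This proves (1.6). $\square$

### A.2 Gluing

*Proof of Lemma 2.2.* Let $\varrho$ be the first time that $\|\omega\|_m\ge q^{C_0}$, with $C_0$ such that $\mathbb P(\varrho\le t)\le q^{-3}$. Put $\tau=q^{-C_1}$ and $t_0=t-\tau$. We choose $C_1$ last, and the exponents $C$ below do not depend on it.

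Let $\chi(r)=\sin(\pi(r-t_0)/\tau)$ and $0\le a\le\tau^2$. On $[t_0,t\wedge\varrho]$, solve

$$\dot\zeta+\nu A\zeta+L_\omega\zeta+a\chi B(\zeta,\zeta)=0,\qquad\zeta_{t_0}=e_k .$$

Since $\|B(f,g)\|_{m-1}\le C\|f\|_m\|g\|_m$, we have

$$\frac d{dr}\|\zeta\|_{m+1}^2+c\nu\|\zeta\|_{m+3}^2\le C\nu^{-1}(\|\omega\|_m^2+\|\zeta\|_m^2)\|\zeta\|_m^2 .$$

For large $C_1$ the solution exists, and $\sup\|\zeta\|_{m+1}^2+\int\|\zeta\|_{m+3}^2\le q^C$.

Let $\omega^a$ solve (1.1) with the extra drift $a\dot\chi\zeta$ on $[t_0,t\wedge\varrho]$. On $\{\varrho>t\}$, it equals $\omega+a\chi\zeta$ on $[t_0,t]$ and equals $\omega$ elsewhere. In particular, $w$ and $\eta_{t_0}$ are unchanged.

By Assumption 1.2, the squared Cameron–Martin norm of this shift is at most $a^2\tau^{-2}q^C\le1$. Girsanov's theorem and the Cauchy–Schwarz inequality give, for every set $\mathcal E$ of paths,

$$\mathbb P(\omega\in\mathcal E)^2\le3\,\mathbb P(\omega^a\in\mathcal E). \tag{A.2}$$

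Work on $\{\varrho>t\}$, and let $\eta^a$ solve (1.2) along $\omega^a$. By (1.6) and (A.1), $\|\eta^a_r\|_{m-1}\le q^C\|\eta_{t_0}\|$ on $[t_0,t]$. The equations then give

$$\|\zeta_r-e_k\|_2\le\tau q^C,\qquad\|\eta_r^a-\eta_{t_0}\|_1\le\tau q^C\|\eta_{t_0}\|,\qquad\|(\Phi_{r,t}-1)f\|\le\tau q^C\|f\|_{m-2}.$$

Insert these in $\eta^a_t-\eta_t=-a\int_{t_0}^t\chi\,\Phi_{r,t}L_{\zeta_r}\eta_r^a\,dr$. We get

$$\Big\|\eta^a_t-\eta_t+\frac{2a\tau}\pi L_k\eta_{t_0}\Big\|\le a\tau^2q^C\|\eta_{t_0}\|. \tag{A.3}$$

Let $\mathcal E$ be the set of paths on which

$$\|w\|\le q,\qquad|\langle L_k\eta_{t_0},w\rangle|\ge\|\eta_{t_0}\|/(2q),\qquad|\langle\eta_t,w\rangle|\le\tau^4\|\eta_{t_0}\| .$$

Take $J=\lceil q^3\rceil$ and $a_j=j\tau^2/J$ for $1\le j\le J$. If two of the paths $\omega^{a_j}$ lay in $\mathcal E$, then (A.3) would give

$$2\tau^4\ge\tau^3/(\pi Jq)-\tau^4q^C .$$

This is false for large $C_1$. Summing (A.2) over $j$ therefore gives $\mathbb P(\mathcal E)^2\le6q^{-3}$.

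The event in the lemma, with $\tau^4/2$ in place of $q^{-C}$, is contained in $\mathcal E\cup\{\varrho\le t\}$. This proves the claim. $\square$

*Proof of Lemma 2.3.* We may use complex modes, since each is a combination of two real ones. Write $E_p=e^{ip\cdot x}$. Then

$$L_{E_k}E_p=(k\wedge p)(|k|^{-2}-|p|^{-2})E_{p+k}.$$

With $p'=p+j$, the operator $L_{E_{j-k}}L_{E_k}$ sends $E_p$ to $E_{p'}$ times

$$(k\wedge p)\big(|k|^{-2}-|p|^{-2}\big)\,\big((j-k)\wedge p'\big)\,\frac{p'\cdot(2k+p-j)}{|k-j|^2|k+p|^2}.$$

Take $k=\Lambda d$, where $\Lambda>|j|$ is an integer and $d\in\{(1,0),(0,1),(1,1),(1,-1)\}$. Put $\rho=1+|p|+|j|$. After multiplication by $\Lambda$, this coefficient equals

$$\frac{2(d\wedge p)(d\wedge p')(d\cdot p')}{|p|^2|d|^4}+O(\rho^6/\Lambda).$$

For $\rho\le\Lambda/2$ this follows by expansion. Otherwise both the scaled coefficient and the main term are $O(\rho^5)$, since $|p|,|k+p|\ge1/n$.

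Identify $\mathbb R^2$ with $\mathbb C$. The numerator is the cubic form $\operatorname{Im}(\bar dp)\operatorname{Im}(\bar d^2p'^2)$ in $d$, and its $\bar d^3$ coefficient is $-pp'^2/4$. A cubic form is determined linearly by its values at our four directions. So a fixed linear combination of the scaled products approximates the operator

$$S_jE_p=\frac{(p+j)^2}{\bar p}E_{p+j}.$$

A product of two such approximations differs from $S_iS_j$ by at most $C\Lambda^{-1}(1+|i|+|j|)^{12}$, as an operator from $H^{12}$ to $L^2$. We will take $\Lambda$ to be a large power of $q$. It thus suffices to find $|i|,|j|\le q^C$ with $|\langle S_iS_jv,w\rangle|\ge q^{-C}$.

Choose $|p_0|,|p_1|\le Cq$ with $|\hat v_{p_0}|,|\hat w_{p_1}|\ge c/q$, and put $l=p_1-p_0$. Then

$$d_j:=\langle S_{l-j}S_jv,w\rangle=\sum_pc_p\frac{(p+j)^2}{\overline{p+j}},\qquad c_p=\hat v_p\,\overline{\hat w_{p+l}}\,\frac{(p+l)^2}{\bar p}.$$

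These are the Fourier coefficients of the periodic distribution $F\mathcal G$, where

$$F=\sum_pc_pE_{-p},\qquad\mathcal G=\sum_{p\in\xi+\mathbb Z^2}\frac{p^2}{\bar p}E_p .$$

We have $\|F\|_{C^{12}}\le q^C$, $\sup|F|\ge|c_{p_0}|\ge q^{-C}$, and $|d_j|\le q^C(1+|j|)$.

By Poisson summation, $(\partial_1-i\partial_2)\mathcal G$ is a sum of nonzero multiples of $(\partial_1+i\partial_2)^2\delta$, placed at the points of $2\pi\mathbb Z^2$. So $\mathcal G$ is meromorphic in $\bar x$, with poles of order three at these points. It has finitely many zeros per cell.

Choose a ball of radius $q^{-C}$, at distance at least $q^{-C}$ from the zeros and poles, on which a fixed rotation of $F$ has real part at least $q^{-C}$. Let $\varphi\ge0$ be a bump function of integral one in this ball. Then $\|\varphi/\mathcal G\|_{C^6}\le q^C$. Testing $F\mathcal G$ against $\varphi/\mathcal G$ gives

$$q^{-C}\le\Big|\int F\varphi\Big|\le q^C\sum_j|d_j|(1+|j|)^{-6}.$$

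The terms with $|j|$ above a large power of $q$ are negligible. One of the remaining $d_j$ is therefore at least $q^{-C}$ in modulus. $\square$

### A.3 Slow decay

*Proof that $\mathbb P_\mu(\mathcal R^c)\le C/T$.* The Kato–Ponce inequality [12] gives $|\langle B(\omega,\omega),\omega\rangle_s|\le C\|\omega\|_s^3$. So $\rho=(1+\|\omega\|_s^2)^{1/2}$ satisfies $d\rho\le C\rho^2dt+dM$, with $d\langle M\rangle\le C\nu\,dt$. By Lemma 1.3,

$$\mathbb E_\mu\sup_{t\le T}\|\omega_t\|_s\le CT .$$

Markov's inequality handles the first condition.

For the third condition, use

$$d\big((G\omega)\circ X_t\big)=\big([u\cdot\nabla,G]\omega-\nu AG\omega\big)\circ X_t\,dt+\sqrt\nu\,(G\,dW)\circ X_t .$$

The flow preserves area, so the martingale has quadratic variation at most $C\nu t$ in $L^2$. By (3.1),

$$\mathbb E_\mu\sup_{t\le T}\|\omega_t\circ X_t-\omega_0\|\le C(T\epsilon+\sqrt{\nu T})\le CT\epsilon .$$

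For the second condition we adapt the small ball estimate of [15]. Put $E=\|\omega\|_{-1}^2$, $b_-=\sum|k|^{-2}b_k^2$ and $r=1/(s+1)$. Choose $\varphi$ with $\varphi'(E)=(1+E/\delta^2)^{-r}$. The quadratic variation of $E$ grows at rate at most $4\nu b_-E$. Itô's formula and stationarity give

$$(1-2r)\,b_-\,\mathbb E_\mu\varphi'(E)\le2\,\mathbb E_\mu\varphi'(E)\|\omega\|_{s-1}^2\le C\delta^{2r}.$$

Here we used $\|\omega\|_{s-1}^2\le E^r\|\omega\|_s^{2(1-r)}$. Hence $\mu(\|\omega\|\le\delta)\le C\delta^{2r}$. Take $\delta=T^{-s}$. $\square$

### A.4 Fast growth

*Proof of Lemma 4.3.* By compactness we may fix $a$ and $\xi$. Let $\psi$ be as in Lemma 4.2, and put $V_t=e^{-tL_\psi}$. The map $g\mapsto B(g,\psi)$ is compact. So $V_t$ is the unitary transport operator $U^0_t$ plus a compact operator.

The spectrum of $V_1$ outside the closed unit disc therefore consists of isolated eigenvalues of finite multiplicity. By Lemma 4.2 it is nonempty. Let $\Pi$ be the Riesz projection for the eigenvalues of largest modulus. There are $\sigma_1>\sigma_2>0$ such that, for large $t$,

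$$\|V_t\Pi f\|\ge e^{\sigma_1t}\|\Pi f\|,\qquad\|V_t(1-\Pi)f\|\le e^{\sigma_2t}\|(1-\Pi)f\| .$$

Fix $T_*$ large, and take $T_0\in[T_*,2T_*]$ that divides $S$. Every operator within distance $3$ of $V_{T_0}$ preserves the cone $\{\|(1-\Pi)f\|\le\|\Pi f\|\}$. On this cone it multiplies $\|\Pi f\|$ by at least $e^{\sigma_1T_0}/2$.

Let $\Theta_j$ be translation by the phases of $z_{jT_0}$, with the first phase set to zero if $a_1=0$. Lift the phases so that consecutive ones are close. It suffices to show that, for small $\delta$,

$$\|\Theta_{j+1}^{-1}\Phi_{jT_0,(j+1)T_0}\Theta_j-V_{T_0}\|\le3. \tag{A.4}$$

Consider any sequence of such intervals with $\delta\to0$ and $T_0$ convergent. Translate so that $j=0$ and $\Theta_0=1$. Then $\omega\to\psi$ in $L^1([0,T_0];H^{s/2})$, and $\Theta_1\to1$ strongly.

Since $s/2>1$, the operators $\mathcal A_r=-B(\cdot,\omega_r)$ converge in $L^1_r$, in operator norm, to the compact operator $-B(\cdot,\psi)$. The operators $\Phi_{r,t}$ and $U_{0,r}^*$ are uniformly bounded. They converge strongly to $V_{t-r}$ and $(U_r^0)^*$, as one sees by applying Duhamel's formula to smooth solutions of the limit equations. It follows that

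$$\Phi_{0,T_0}-U_{0,T_0}=\int_0^{T_0}\Phi_{r,T_0}\mathcal A_rU_{0,r}\,dr$$

converges in operator norm to $V_{T_0}-U^0_{T_0}$. The limit is compact, so this remains true after multiplication by $\Theta_1^{-1}$. Both transport propagators are contractions. The left side of (A.4) is thus at most $2+o(1)$. $\square$

*Proof of Lemma 4.4.* Let $\tau$ be the minimum of $\tau_0=C_1R^2/\nu$ and the first time that $\|z\|\ge R$. Start from $\mu$, and let $\tilde{\mathbb P}$ be the law with the extra drift $2\nu z$ before $\tau$.

The Euler invariant $F=2\|\omega\|_{-1}^2-\|\omega\|^2$ is at most $\|z\|^2$. Before $\tau$ it satisfies

$$dF\ge\nu(b_*+2\|z\|^2)\,dt+dM .$$

Hence

$$\nu\,\tilde{\mathbb E}\int_0^\tau(b_*+2\|z\|^2)\,dt\le R^2+C .$$

So the relative entropy of $\tilde{\mathbb P}$ with respect to $\mathbb P_\mu$ is at most $CR^2$. Also $\tilde{\mathbb P}(\tau=\tau_0)\le\frac1{10}$ for large $C_1$.

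The extra drift does not affect $Q=\|\omega\|^2-\|\omega\|_{-1}^2$, which satisfies

$$dQ\le\nu(C-c\|y\|_s^2)\,dt+dM,\qquad d\langle M\rangle\le C\nu Q\,dt .$$

The drift of $Q^{100}$ is at most $C\nu$. So $\tilde{\mathbb E}Q_\tau^{100}\le CR^2$, and

$$\nu\,\tilde{\mathbb E}\int_\tau^{\tau+2/\nu}\|y\|_s^2\,dt\le CR^{1/50}=o(D).$$

After $\tau$, the function $\rho=(1+\|\omega\|^2)^{1/2}$ satisfies

$$d\rho\ge-\nu(\rho+C\|y\|_s^2)\,dt+dM,\qquad d\langle M\rangle\le C\nu\,dt .$$

Therefore $\tilde{\mathbb E}\sup_{t\le1/\nu}(\rho_\tau-e^{\nu t}\rho_{\tau+t})=o(R)$.

With $\tilde{\mathbb P}$-probability at least $\frac12$, we thus have both $\|\omega\|\ge R/4$ on $[\tau,\tau+1/\nu]$ and $\nu\int_\tau^{\tau+2/\nu}\|y\|_s^2\le D/4$. On this event, the time shift of $\mathcal C$ by $t$ occurs for a set of times $t\le\tau_0+1/\nu$ of measure at least $1/(2\nu)$.

By the entropy inequality, the same event has $\mathbb P_\mu$-probability at least $e^{-CR^2}$. Stationarity gives

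$$(\tau_0+1/\nu)\,\mathbb P_\mu(\mathcal C)\ge e^{-CR^2}/(2\nu),$$

which proves the claim. $\square$

### A.5 The averaged inequality

*Proof of Lemma 5.3.* Take $q=\hat q+N(v)$. By (1.3) and (1.4), the logarithmic increments in (5.2) and (5.3) have second moments at most $q^C$. Also $\Gamma Z\le q^2$. Fix $j$ so large that events of probability $O(q^{-j})$ contribute at most $1$ to the expectations. Lemma 5.2 then bounds the left side of (5.2) from below by

$$\mathbb E\big[\Gamma Z1_{\mathcal R}-C_*Y\log q\big].$$

Now use $\log q\le M\ell+\nu^Mq$ and $\mathbb EY\le\hat q^C$. This gives (5.2) with

$$\mathcal J(\omega_0)=\mathbb E_{\omega_0}\big[(\Gamma-C_*M\ell)Z1_{\mathcal R}-C_*M\ell\,(1+I1_{\mathcal R^c})\big].$$

For small $\nu$ we have $C_*M\ell\le\Gamma/2$. The set $\mathcal R$ is open, $Z$ is lower semicontinuous in the path, and $I$ is continuous. Fatou's lemma and (1.3) show that $\mathcal J$ is lower semicontinuous, with $|\mathcal J|\le\hat q^C$.

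Propositions 3.1 and 4.1, together with $\mathbb E_\mu I^2\le CT^2$, give

$$\int\mathcal J\,d\mu\ge\frac\Gamma2\Big((T/T_1-1)e^{-C\ell^{4/5}}-C\Big)-CM\ell\sqrt T .$$

Since $T\ge\nu^{-\gamma}$, this is at least $T\exp(-C\ell^{4/5})$ for small $\nu$, after enlarging $C$.

It remains to prove (5.3). If the indicator equals one, it follows from the second moment bound. Otherwise put $v=\eta_0$. Let $\omega^\circ$ be the periodic solution from $P\omega_0$ with the same noise, and let $\Phi$ be its propagator.

By (1.3), except with probability $O(q^{-j})$, both solutions are bounded by $q^{1/2}\hat q^C$ in $H^m$ on $[0,T]$. On this event and the event of Lemma 5.2,

$$\|\Phi_{0,T}v\|\ge\exp(-q\hat q^C)\|v\| .$$

The difference $d=\omega-\omega^\circ$ solves (1.2) around the mean of the two solutions. So $\|d_t\|_2\le\exp(q\hat q^C)\|v\|_2$. Moreover, $d_t-\Phi_{0,t}v$ solves (1.2) around $\omega^\circ$, with zero initial value and source $-B(d,d)$. Since $\|v\|_2\le Cq\|v\|$, we obtain

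$$\|\eta_T-\Phi_{0,T}v\|\le\exp(q\hat q^C)\|v\|^2 .$$

If the exponent in the indicator is large enough, this is at most $\frac12\|\Phi_{0,T}v\|$. So (5.1) holds for $\eta_T$, with a larger constant. Taking expectations as above gives (5.3). $\square$
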